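\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bg}{\mathbf g}

\title[Infinite-energy solutions of the Yamabe equation]{Infinite-energy entire solutions of the Yamabe equation with scale-invariant decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge3$ we construct uncountably many solutions of the Yamabe equation in $\R^n$ that decay at the scale-invariant rate $|x|^{-(n-2)/2}$ and have infinite energy. Their Kelvin transforms have a non-removable isolated singularity with vanishing Pohozaev invariant. Neither phenomenon occurs for positive solutions. The solutions are infinite sequences of nested rings of bubbles. They are obtained by a finite-dimensional reduction whose pointwise estimates do not depend on the number of bubbles.
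\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Decay and finiteness of the energy}

Let $n\ge3$ and $2^*=\frac{2n}{n-2}$. We consider the Yamabe equation
\begin{equation}\label{eq}
-\Delta u=n(n-2)|u|^{2^*-2}u
\end{equation}
in $\R^n$, and we call $\int|u|^{2^*}$ the energy of $u$. By the theorem of Caffarelli, Gidas and Spruck \cite{CGS}, every positive solution is a translate of a dilate of the standard bubble
\[U(x)=(1+|x|^2)^{-\frac{n-2}2}.\]
In particular it has finite energy. Sign-changing solutions may have infinite energy, as the periodic solutions of one variable show, but these do not decay. On the other hand, if $\limsup_{|x|\to\infty}|x|^{\frac{n-2}2}|u(x)|$ is smaller than a dimensional constant, then $u$ is stable outside a compact set by Hardy's inequality, and has finite energy by a theorem of Farina \cite{Farina}.

This leaves a basic question. Must a solution that tends to zero at infinity have finite energy? Is this true at least under the scale-invariant bound $|u|\le C|x|^{-\frac{n-2}2}$, with no smallness of $C$? We show that the answer is negative in all dimensions.

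\begin{theo}\label{main}
Let $n\ge3$. There are uncountably many solutions $u\in C^2(\R^n)$ of \eqref{eq}, pairwise distinct up to conformal transformations and change of sign, such that
\[|u(x)|\le C(1+|x|)^{-\frac{n-2}2}\quad\text{and}\quad C^{-1}\log R\le\int_{B(0,R)}|u|^{2^*}\le C\log R\]
for all $x\in\R^n$ and all large $R$, where $C$ depends on $u$.
\end{theo}

These solutions lie in weak $L^{2^*}$ and in $L^q$ for every $q>2^*$. Their decay is the fastest one compatible with infinite energy, and their energy grows as fast as this decay allows. Theorem \ref{main} follows from a more precise statement. Set
\[\sigma(k)=\sum_{l=1}^{k-1}\Big(2\sin\frac{\pi l}k\Big)^{2-n},\]
which is comparable to $k^{n-2}$ if $n\ge4$ and to $k\log k$ if $n=3$. We write $a\lesssim b$ if $a\le C(n)b$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{theo}\label{precise}
Let $n\ge3$. There is $k_*=k_*(n)$ with the following property. Let $(k_j)_{j\ge1}$ be even integers with $k_j\ge k_*$ and $\frac12\le k_{j+1}/k_j\le2$. Then there are a solution $u\in C^2(\R^n)$ of \eqref{eq} and radii $R_j\uparrow\infty$ such that, for $j\ge2$ and $\Omega_j=\{R_{j-1}\le|x|\le R_j\}$,
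\[\frac{R_j}{R_{j-1}}\asymp\sigma(k_j)^{\frac2{n-2}},\qquad\int_{\Omega_j}|u|^{2^*}\asymp k_j,\qquad\sup_{\Omega_j}|x|^{\frac{n-2}2}|u|\asymp\sigma(k_j).\]
Moreover $\Omega_j$ contains a sphere centred at $0$ on which both $\max|x|^{\frac{n-2}2}u$ and $-\min|x|^{\frac{n-2}2}u$ are $\gtrsim1$.
\end{theo}

The Pohozaev invariant of a solution in a punctured ball is the flux, through a sphere around the puncture, of the vector field $J_X(u)$ in \eqref{J} with $X(x)=x$. It vanishes for the Kelvin transform of an entire solution. Theorem \ref{precise}, applied with $k_j=k_*$ and with $k_j=2^jk_*$, therefore gives:

\begin{coro}\label{sing}
For every $n\ge3$, equation \eqref{eq} has a solution in $\R^n\setminus\{0\}$ with $|u|\le C|x|^{-\frac{n-2}2}$ and zero Pohozaev invariant, whose singularity at $0$ is neither removable nor asymptotically radial. It also has a solution with zero Pohozaev invariant for which $|x|^{\frac{n-2}2}|u|$ is unbounded near $0$.
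\end{coro}

For \emph{positive} solutions isolated singularities are well understood. Near such a singularity $|x|^{\frac{n-2}2}u$ is bounded and $u$ is asymptotically radial, and the singularity is removable exactly when the Pohozaev invariant vanishes; see \cite{CGS} and Korevaar--Mazzeo--Pacard--Schoen \cite{KMPS}. This description was extended to non-flat metrics by Marques \cite{Marques} for $n\le5$, and recently up to dimension $29$ by Han--Jiang--Wang--Xiong--Zhang \cite{HJWXZ}, who also announce counterexamples for $n\ge30$. By Corollary \ref{sing}, each of the three assertions fails for the flat metric in every dimension once $u$ may change sign.

Many \emph{sign-changing} solutions of finite energy are known. Ding \cite{Ding}, Clapp \cite{Clapp} and Fern\'andez--Petean \cite{FP} obtained them using continuous symmetries. The work closest to ours is that of del Pino--Musso--Pacard--Pistoia \cite{DMPP1,DMPP2}. They constructed the \emph{crown}, which is a positive bubble surrounded by a regular ring of $k$ small negative bubbles, with $k$ large. Solutions with several rings were found by Medina--Musso--Wei \cite{MMW}, Medina--Musso \cite{MM} and Li--Sun \cite{LS}. Nondegeneracy results are due to Musso--Wei \cite{MW} and, more recently, Neves--Pistoia \cite{NP} and Liu--Sun \cite{LiuSun}. Sun--Wei--Yang \cite{SWY} used the crown as a blow-up profile in the Brezis--Nirenberg problem. The entire solutions built by gluing in these works have a single generation of small bubbles. To our knowledge, no entire solution of infinite energy that tends to zero at infinity was previously known.

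\subsection{Strategy of proof and organisation of the paper}

A tower of concentric bubbles cannot give an entire solution, because the neck between two consecutive bubbles carries a nonzero Pohozaev flux. In a crown, the flux around each small bubble is cancelled by the other bubbles of the ring. We therefore replace one small bubble by the central bubble of a new crown, and repeat this indefinitely. The crowns shrink to a point, which we send to infinity. There are three difficulties.

First, the number of bubbles is unbounded. We measure the remainder pointwise against the sum of the positive bubbles. This weight comes from the $C^0$-theory of Druet--Hebey--Robert \cite{DHR}. It was combined with a fixed-point argument on sign-changing bubble-trees by Premoselli \cite{Premoselli}; see also Deng--Sun--Wei \cite{DSW}. In those works the number of bubbles is fixed. In Section \ref{secred} we obtain uniform constants by solving one equation for each bubble, on its own copy of $\Sn$. This is a conformally invariant form of the splitting used in \cite{DMPP1}.

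Second, the rings lose their dihedral symmetry, and their long-wave deformations cost very little energy. We write the reduced equations as flux conditions, in the manner of Schoen \cite{Schoen} and Kapouleas \cite{Kapouleas}, and diagonalise them by the discrete Fourier transform, as in \cite{MW}. The uniform bounds that we need are proved in the Appendix.

Third, each crown can rotate with respect to the previous one. The torque is of order $k^{3-2n}$ up to logarithms, far below the accuracy of the reduction. We compute it in Section \ref{secangle} by comparison with an exact local solution.

Section \ref{secprel} defines the bubble-trees, Section \ref{secbal} studies the reduced equations, and Section \ref{secproof} proves the theorems.

\section{Preliminary material}\label{secprel}

\subsection{Conformal conventions}

Put $s=n-2$, $\gamma=s/2$, $p=2^*-1$, $f(u)=n(n-2)|u|^{p-1}u$ and $F(u)=\int_0^uf$. We identify $\R^n\cup\{\infty\}$ with $\Sn\subset\R^{n+1}$. A \emph{chart} is a coordinate $y=g(x)$, with $g$ a M\"obius transformation. In this chart a function $u$ is read as $|g'|^{-\gamma}u$ and a right-hand side $m$ as $|g'|^{-p\gamma}m$. The equation $-\Delta u=f(u)+m$ then has the same form in all charts, and a quotient of two functions is a scalar on $\Sn$. Each chart determines a round metric $4U^{4/s}|dx|^2$, for which
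\[-\Delta(U\psi)=U^p\big(L\psi+f'(1)\psi\big),\qquad L=-4(\Delta_{\Sn}+n).\]
The kernel $\cN$ of $L$ is spanned by the coordinate functions of $\R^{n+1}$. Fix a smooth radial function $\eta\ge0$, $\eta\not\equiv0$, supported in $\{|x|\le\frac12\}$. For $g\in L^1(\Sn)$ there is a unique pair $\psi\perp\cN$, $c\in\cN$ with $L\psi=g+\eta c$, and
\begin{equation}\label{Linv}
\|\psi\|_{L^1}\lesssim\|g\|_{L^1},\qquad\|\psi\|_{W^{2,2n}}+|c|\lesssim\|g\|_{L^{2n}}.
\end{equation}
Recall that $W^{2,2n}\subset C^{1,1/2}$.

For a conformal Killing field $X$ put $Xu=X\cdot\nabla u+\frac\gamma n(\operatorname{div}X)u$ and
\begin{equation}\label{J}
J_X(u)=(Xu)\nabla u-\Big(\frac12|\nabla u|^2-F(u)\Big)X-\frac\gamma{2n}u^2\,\nabla\operatorname{div}X .
\end{equation}
If $-\Delta u=f(u)+m$, then $\operatorname{div}J_X(u)=-m\,Xu$. The integral of $m\,Xu$ over a set does not depend on the chart. Its integral over $\Sn$ is zero if $u$ is regular on $\Sn$, by the conformal invariance of the action. Where $m=0$, the function $Xu$ solves the linearised equation.

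We identify $\R^2\times\{0\}$ with $\mathbb C$ and denote its unit circle by $\cC$. Let $G$ be the group generated by the reflection $x_2\mapsto-x_2$ and by $O(n-2)$ acting on the last variables. Let $\mathfrak g$ be the span of the $G$-invariant fields $e_1$, $x$ and
\[Y=\tfrac12(1-|x|^2)e_1+x_1x .\]
The flow $\mathsf R_\theta$ of $Y$ rotates $\Sn$ by the angle $\theta$. Thus $YU=0$. On $\cC$ we have $Y(e^{i\phi})=\cos\phi\,e^{i\phi}$.

\subsection{The field of a circle}

Define a function $\Gamma$ on $\Sn$ by
\[U\Gamma=\frac{2^{-\gamma}}{2\pi}\int_0^{2\pi}|x-e^{i\phi}|^{-s}\,d\phi .\]
It is the mean over $\omega'\in\cC$ of $|\omega-\omega'|^{-s}$, with the distance of $\R^{n+1}$. Hence it is invariant under $O(2)\times O(n-1)$, and orthogonal to $\cN$. Let $\psi_*\perp\cN$ solve $L\psi_*=-f'(1)\Gamma$ and put $\varphi=\psi_*-\Gamma$. Then $L\varphi$ is a nonzero multiple of the length measure on $\cC$.

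If $n=3$, then $\Gamma$ has a logarithmic singularity and $\psi_*\in C^1$. By symmetry $\psi_*$ equals a constant $c_0$ on $\cC$, and its gradient vanishes there. If $n\ge4$ we set $c_0=0$. Finally let
\[\mathfrak b(\theta)=\big(\nabla^2\varphi(e_2,e_2)+\varphi\big)\big(\mathsf R_\theta(\infty)\big),\]
where $\nabla^2$ is the Hessian of $\Sn$. By Lemma \ref{ode}, $\mathfrak b$ is even and $\mathfrak b''(0)\neq0$. We fix $\theta_0\in(0,\frac1{10})$ with $\mathfrak b'(\theta_0)\ne0$.

\subsection{The bubble-trees}

Fix a sequence $(k_j)$ as in Theorem \ref{precise} and a depth $J\ge1$. The \emph{vertices} are the root $(0,0)$ and the pairs $(j,l)$ with $1\le j\le J$ and $l\in\mathbb Z/k_j\mathbb Z$. The vertices $(j,l)$ form \emph{ring $j$}, and their parent $(j-1,0)$ is its \emph{centre}. Vertices that are not centres are \emph{leaves}. Each vertex $\alpha=(j,l)$ has the sign $\vs_\alpha=(-1)^j$ and a chart $x^\alpha$, defined below. We denote by $U_\alpha$ the function that reads $U$ in the chart $x^\alpha$. The root has the standard chart.

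When working with ring $j$ we write $x$ for the chart of its centre, and
\[k=k_j,\quad h=\frac{2\pi}k,\quad\sigma=\sigma(k),\quad\Lambda=\sigma h^s,\quad\ve=\frac k\sigma,\quad\delta=\frac{\delta_0}{\log k}.\]
Here $\delta_0\in(0,1)$ is a dimensional constant fixed in Proposition \ref{ring}. We have $\Lambda\asymp1$ if $n\ge4$ and $\Lambda\asymp\log k$ if $n=3$. In all cases $h^s=o(\ve)$. These quantities are comparable for consecutive rings, so we do not distinguish them in estimates. The symbol $o(1)$ denotes a quantity that tends to zero as $k_*\to\infty$, \emph{uniformly in $J$, in $(k_j)$, in the vertex and in all the parameters below}. We always assume that $k_*$ is large.

For a sequence $g$ on $\mathbb Z/k\mathbb Z$ put $\hat g_m=\frac1k\sum_lg_le^{-imlh}$ for $-\frac k2<m\le\frac k2$, and $\|g\|_d=\sum_m(1+|m|)^d|\hat g_m|$. We write $|g|_\infty=\max|g_l|$. The norm $\|\cdot\|_0$ is submultiplicative, and
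\begin{equation}\label{norms}
\|g\|_0\le\sqrt k\,|g|_\infty,\qquad\|g\|_{-1}\lesssim|g|_\infty,\qquad\|g-g_{\cdot-l}\|_{d-1}\le|l|h\|g\|_d .
\end{equation}
Ring $j$ has the following parameters.
\begin{itemize}
\item A \emph{shape} $\bp=(a,r,t,\lambda)$. Here $a,r$ are even real sequences with $\hat r_{\pm1}=0$, $t$ is an odd real sequence, $\lambda\in\R$, and
\[\|\bp\|:=\|a\|_0+\|r\|_1+\|t\|_1+|\lambda|\le\delta .\]
\item \emph{Offsets} $(\nu_l,\xi_l)\in\R\times\mathbb C$ with $|(\nu_l-1,\xi_l)|\le\frac1{10}$ and $(\nu_{-l},\xi_{-l})=(\nu_l,\bar\xi_l)$.
\item If $j<J$, an \emph{angle} $\theta_j\in[-\theta_0,\theta_0]$.
\end{itemize}
With $\varpi=2^{-\gamma}(1+c_0\ve)$ we set
\[\zeta_l=r_l+i(lh+t_l),\qquad x_l=e^{\zeta_l},\qquad q_l=\mu_l^\gamma=\varpi\sigma^{-1}(1+a_l)e^{\gamma r_l}.\]
Then $|x_l-x_{l'}|=(1+O(\delta))|e^{ilh}-e^{il'h}|$ and $\mu_l\asymp\mu:=\sigma^{-1/\gamma}\lesssim h^2$. For $\alpha=(j,l)$ we define
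\[y_\alpha=\frac{x-x_l}{\mu_l},\qquad z_\alpha=\frac{y_\alpha}{|y_\alpha|^2},\qquad
x^\alpha=\begin{cases}(y_\alpha-\xi_l)/\nu_l&\text{if $\alpha$ is a leaf,}\\ \mathsf R_{\theta_j}\big((y_\alpha-\xi_l)/\nu_l\big)&\text{otherwise.}\end{cases}\]
Let $P_\alpha$ be the point $z_\alpha=0$, and let $B_\alpha=B(x_l,h/3)$. The ball of the root is $\Sn$. The balls of a ring are disjoint, and
\begin{equation}\label{nest}
\{|x^\alpha|\le2\}\subset\{|y_\alpha|\le3\}\subset B_\alpha .
\end{equation}

\section{Pointwise estimates on the bubble-tree}\label{secred}

\subsection{Interaction of the bubbles}

Let $W=\sum_\beta U_\beta$. Let $W_\alpha^+$ be the sum of the $U_\beta$ over $\alpha$ and its descendants, and let $W_\alpha^-=W-W_\alpha^+$. Put
\[\tau_\alpha^+=\frac{W_\alpha^+}{U_\alpha}-1,\qquad\tau_\alpha^-=\frac{W_\alpha^-}{U_\alpha},\qquad\tau_\alpha=\tau_\alpha^++\tau_\alpha^-.\]
A bar denotes truncation: $\bar\tau=\min(\tau,1)$. Norms of quantities indexed by $\alpha$ refer to the round metric of the chart $x^\alpha$. Let $\varrho=1+\frac1n$.

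\begin{lemma}\label{geom}
For every vertex $\alpha$ the following hold.
\begin{enumerate}
\item[(i)] $\tau_\alpha^+\lesssim\ve$ where $\operatorname{dist}(x^\alpha,\cC)\ge\frac14$.
\item[(ii)] $W_\alpha^-\lesssim1$ on $B_\alpha$, in the chart $x$ of the parent of $\alpha$. Consequently
\begin{equation}\label{taum}
\tau_\alpha^-\lesssim h^s(1+|y_\alpha|)^s\quad\text{on }B_\alpha .
\end{equation}
\item[(iii)] At a point where $\alpha$ is the last vertex whose ball contains it, $W\lesssim U_\alpha+U_{\alpha'}$, with $\alpha'$ the parent of $\alpha$. In particular $W^p\lesssim\sum_\beta U_\beta^p$ everywhere.
\item[(iv)] $\|\bar\tau_\alpha^-\|_{L^1}\lesssim h^s$ and $\|\bar\tau_\alpha^+\|_{L^\varrho}\lesssim\ve$. Moreover $\|\bar\tau_\alpha\|_{L^{2n}}\lesssim k^{-1/(2n)}$ if $n\ge4$, and $\|\bar\tau_\alpha\|_{L^{2n}}\lesssim\ve$ if $n=3$.
\end{enumerate}
\end{lemma}

For the root $W^-_\alpha=0$, and the term $U_{\alpha'}$ is absent.

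\begin{proof}
For a given ring let $S=\sigma^{-1}\sum_l|x-x_l|^{-s}$. Then $S\lesssim U$ outside the balls of the ring. Inside the $l$-th ball the same bound holds for the sum with the $l$-th term omitted. Also $S\lesssim\ve U$ where $\operatorname{dist}(x,\cC)\ge\frac14$.

Suppose that $\tau_\beta^+\le1$ on $\{|x^\beta|\ge2\}$ for all $\beta$ in the ring. By \eqref{nest}, its centre $\alpha$ then satisfies
\begin{equation}\label{taup}
\tau_\alpha^+\lesssim S/U\quad\text{outside }\textstyle\bigcup_lB(x_l,3\mu_l).
\end{equation}
Since $\ve=o(1)$, a descending induction proves \eqref{taup} and (i), with no loss in the constants.

The first assertion of (ii) implies \eqref{taum}, because $\mu^\gamma\lesssim h^s$. It therefore implies $\tau_\alpha^-\le1$ on $\{|x^\alpha|\le2\}$. For a child $\beta$ of $\alpha$ we deduce that, on $B_\beta$, $W_\beta^-$ is at most $2U$ plus a constant times the sum $S$ with the term of $\beta$ omitted. So (ii) follows by ascending induction. Item (iii) follows from (ii) and \eqref{taup}.

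By \eqref{taum} and $\mu\lesssim h^2$, we have $\bar\tau_\alpha^-\lesssim(h/\operatorname{dist}(\cdot,P_\alpha))^s$ on all of $\Sn$. Likewise $\bar\tau_\alpha^+\lesssim S/U$ everywhere. The first two bounds in (iv) follow, the second by Minkowski's inequality since $s\varrho<n$. They give the third bound when $n\ge4$. If $n=3$, let $d$ be the distance to the set $\{x_l\}$. Then $\bar\tau_\alpha^+\lesssim\ve\log(2+1/d)$, and $\{d<t\}$ has measure $\lesssim t^2$ for $t\le1$. This gives the last bound.
\end{proof}

\subsection{The finite-dimensional reduction}

\begin{prop}\label{LS}
For every choice of the parameters there are $\psi_\alpha\in W^{2,2n}(\Sn)$ and $c_\alpha\in\cN$, continuous in the parameters, with the following properties. Put
\[u_\alpha=\vs_\alpha U_\alpha(1+\psi_\alpha),\qquad m_\alpha=\vs_\alpha U_\alpha^p\,\eta(x^\alpha)c_\alpha,\qquad u=\sum_\alpha u_\alpha .\]
Then $u$ is $G$-invariant, $-\Delta u=f(u)+\sum_\alpha m_\alpha$, and
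\begin{equation}\label{psi}
|\Delta u_\alpha|\lesssim U_\alpha^p,\qquad\|\psi_\alpha\|_{W^{2,2n}}+|c_\alpha|\lesssim\|\bar\tau_\alpha\|_{L^{2n}}=o(1).
\end{equation}
\end{prop}

\begin{proof}
We solve the system
\begin{equation}\label{system}
L\psi_\alpha=N_\alpha+\eta c_\alpha,\qquad\psi_\alpha\perp\cN,\qquad
N_\alpha=\frac{\vs_\alpha f(u)}{\sum_\beta U_\beta^p}-f(1)-f'(1)\psi_\alpha .
\end{equation}
It means that $-\Delta u_\alpha=U_\alpha^p(\sum_\beta U_\beta^p)^{-1}f(u)+m_\alpha$, so summing over $\alpha$ gives the equation for $u$.

Let $\|\psi\|=\max_\alpha\|\psi_\alpha\|_{L^\infty}\le\frac12$ and $T_\alpha=\vs_\alpha(u-u_\alpha)/U_\alpha$. Then $|T_\alpha|\le\frac32\tau_\alpha$. On $\{\tau_\alpha\le\frac16\}$ the quotient in $N_\alpha$ equals $f(1+\psi_\alpha+T_\alpha)/(1+O(\tau_\alpha^p))$, and $1+\psi_\alpha+T_\alpha\ge\frac14$. Elsewhere $N_\alpha$ and its differential in $\psi$ are bounded, by Lemma \ref{geom}(iii). Therefore
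\begin{equation}\label{N}
N_\alpha=f'(1)\,T_\alpha\mathbf 1_{\{\tau_\alpha\le1/6\}}+O(\psi_\alpha^2+\bar\tau_\alpha^\varrho),\qquad
|DN_\alpha\cdot\dot\psi|\lesssim(|\psi_\alpha|+\bar\tau_\alpha)\|\dot\psi\| .
\end{equation}
By \eqref{Linv} and Lemma \ref{geom}(iv), the system is a fixed-point problem for a contraction on a ball $\{\|\psi\|\le c(n)\}$. The bounds \eqref{psi} follow from \eqref{Linv} and \eqref{N}, after absorbing the term $\psi_\alpha^2$. Continuity and symmetry follow from the uniqueness of the fixed point.
\end{proof}

We define $u_\alpha^\pm$ from the $u_\beta$ in the same way as $W_\alpha^\pm$ from the $U_\beta$. Then $|u_\alpha^\pm|\lesssim W_\alpha^\pm$ and $|\Delta u_\alpha^\pm|\lesssim(W_\alpha^\pm)^p$. Interior elliptic estimates and Lemma \ref{geom} give
\begin{equation}\label{core}
u=\vs_\alpha U+o(1)\quad\text{in }C^1(\{|x^\alpha|\le\tfrac12\}),\text{ in the chart }x^\alpha .
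\end{equation}

\subsection{Matching and first-order expansion}

For $\alpha=(j,l)$ with $j\ge1$, let $V_\alpha$ be $\vs_\alpha u_\alpha^+$ read in the chart $z=z_\alpha$. On $\{|z|\le\frac13\}$ we have $|\Delta V_\alpha|\lesssim1$ and $V_\alpha=U_\alpha+o(1)$, where
\[U_\alpha=\nu_l^\gamma\big(1-2\xi_l\cdot z+(\nu_l^2+|\xi_l|^2)|z|^2\big)^{-\gamma}.\]
So on $\{|z|\le\frac14\}$ the function $V_\alpha$ is bounded in $C^{1,1/2}$ and is $o(1)$-close to $U_\alpha$ in $C^1$. Hence
\begin{equation}\label{M}
M_\alpha:=\Big(V_\alpha(0)^{1/\gamma}-1,\ \frac{\nabla V_\alpha(0)}{sV_\alpha(0)}\Big)=(\nu_l-1,\xi_l)+o(1).
\end{equation}
The $M_\alpha$ have the same symmetries as the offsets. We say that a ring is \emph{matched} if $M_\alpha=0$ for all its vertices. In that case $V_\alpha=1+O(|z|^{3/2})$, that is,
\begin{equation}\label{far}
u_\alpha^+=\frac{\vs_\alpha q_l}{|x-x_l|^{s}}\Big(1+O\Big(\frac{\mu^{3/2}}{|x-x_l|^{3/2}}\Big)\Big)\quad\text{for }|x-x_l|\ge4\mu_l .
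\end{equation}

\begin{lemma}\label{expand}
Let $\alpha$ be the centre of a matched ring. Then, in the chart $x=x^\alpha$:
\begin{enumerate}
\item[(i)] $\vs_\alpha u/U_\alpha=1+\ve\varphi+o(\ve)$, with all derivatives, on the part of $\{|x|\ge2\}$ that lies outside any fixed neighbourhood of $P_\alpha$;
\item[(ii)] $|\psi_\alpha-c_0\ve|+|\nabla\psi_\alpha|=o(\delta)$ within distance $2\delta$ of $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{far} and \eqref{taum}, $T_\alpha/\ve\to-\Gamma$ locally uniformly away from $\cC$ and $P_\alpha$. By Lemma \ref{geom}(iv), $\bar\tau_\alpha/\ve$ is uniformly integrable and $\|\bar\tau_\alpha^\varrho\|_{L^1}=o(\ve)$. So \eqref{N} gives
\[\|N_\alpha+f'(1)\ve\Gamma\|_{L^1}=o(\ve)+o(1)\|\psi_\alpha\|_{L^1}.\]
By \eqref{Linv}, we get first $\|\psi_\alpha\|_{L^1}\lesssim\ve$ and then $\|\psi_\alpha-\ve\psi_*\|_{L^1}=o(\ve)$. This proves (i) in $L^1$. Near the region considered, $\vs_\alpha u$ and $U_\alpha$ are uniformly close positive solutions of \eqref{eq}, and $U_\alpha\varphi$ solves the linearised equation. Interior estimates complete the proof of (i).

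If $n\ge4$, (ii) follows from \eqref{psi} and Lemma \ref{geom}(iv). If $n=3$, the same bounds show that $\psi_\alpha/\ve$ is bounded in $C^{1,1/2}$, so it converges to $\psi_*$ in $C^1$. Since $\ve\asymp\delta/\delta_0$, (ii) follows from the properties of $\psi_*$ on $\cC$.
\end{proof}

\section{The balancing equations}\label{secbal}

For a vertex $\alpha$ and a conformal Killing field $X$, let $\Phi_\alpha(X)$ be the sum of $\int m_\beta\,Xu$ over $\alpha$ and its descendants. This is zero for the root. For $\alpha=(j,l)$ with $j\ge1$, \eqref{nest} gives
\begin{equation}\label{flux}
\Phi_\alpha(X)=-\int_{|x-x_l|=h/4}J_X(u)\cdot\bn=\int_{|z_\alpha|=r_0}J_X(u)\cdot\bn
\end{equation}
for any fixed $r_0\le\frac14$. In each chart $\bn$ is the outer normal.

\subsection{The equations of a ring}

Fix ring $j$. Let $c_n=s|\mathbb S^{n-1}|$ and consider the fields
\[X_l^0=(x-x_l)/\gamma,\qquad X_l^1=ix_l,\qquad X_l^2=x .\]
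They span the dilations about $x_l$ and the translations of $\mathbb C$. Define
\[E_l^d=-\frac{\sigma}{c_n\varpi^2}\,\Phi_{(j,l)}(X_l^d),\qquad\mathcal E=\big(E^0_l,\ E^1_l,\ E^2_l-\lambda(1-\cos lh)\big)_l .\]
The three components of $\mathcal E$ are even, odd and even. The unknown $\lambda$ replaces the mode $\hat r_{\pm1}$, which corresponds to the rotations $\mathsf R_\theta$. Its coefficient vanishes at $l=0$. Let $\cL$ be the linear isomorphism \eqref{defL} of the Appendix.

\begin{prop}\label{ring}
If $\delta_0$ is small enough, every matched ring satisfies $\|\cL^{-1}\mathcal E-\bp\|\le\delta/2$.
\end{prop}

\begin{proof}
\textbf{Step 1: computation of the fluxes.} Let $\alpha$ be the centre and $w=\vs_\alpha(u_\alpha+u_\alpha^-)$. By \eqref{taum} and elliptic estimates,
\begin{equation}\label{w}
w=U(1+\psi_\alpha)+O(h^s)\quad\text{in }C^{1,1/2}(\{|x|\le\tfrac32\}).
\end{equation}
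Define the harmonic function
\[H_l(x)=w(x_l)+\nabla w(x_l)\cdot(x-x_l)-\sum_{l'\ne l}q_{l'}|x-x_{l'}|^{-s}.\]
By \eqref{far},
\begin{equation}\label{H}
\vs_\alpha u^-_{(j,l)}=H_l+O(h^{3/2})\quad\text{in }B_{(j,l)}.
\end{equation}
Put $u^0=H_l-q_l|x-x_l|^{-s}$. On the annulus $\frac h6\le|x-x_l|\le\frac h3$ we have $|\vs_\alpha u-u^0|\lesssim h^{3/2}$, $|\Delta u|\lesssim1$ and $|u^0|+h|\nabla u^0|\lesssim1$. Hence $|\nabla(\vs_\alpha u-u^0)|\lesssim h^{1/2}$ on the sphere $|x-x_l|=\frac h4$.

In \eqref{flux} we may thus replace $u$ by $u^0$ and drop $F$. The error is $O(h^{s+3/2})$ for $X_l^0$, and $O(h^{s+1/2})$ for $X_l^1$ and $X_l^2$. What remains is quadratic in $u^0$. The two pure terms have zero flux, and the cross term gives $-c_nq_l(XH_l)(x_l)$. So
\begin{equation}\label{EH}
E_l^d=\varpi^{-1}(1+a_l)e^{\gamma r_l}(X_l^dH_l)(x_l)+e_l^d,\qquad|e^0_l|+h|e^1_l|+h|e_l^2|\lesssim\Lambda h^{3/2}.
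\end{equation}
For $\zeta=r+i\phi$ let
\[K(\zeta)=(2\cosh r-2\cos\phi)^{-\gamma},\qquad\Theta(\zeta)=\varpi^{-1}e^{\gamma r}w(e^\zeta),\]
and let $(\partial^0,\partial^1,\partial^2)=(\mathrm{id},\partial_\phi,\partial_r)$. Then \eqref{EH} reads
\begin{equation}\label{EK}
E_l^d=(1+a_l)\Big[\partial^d\Theta(\zeta_l)-\frac1\sigma\sum_{l'\ne l}(1+a_{l'})\,\partial^dK(\zeta_l-\zeta_{l'})\Big]+e_l^d .
\end{equation}

\textbf{Step 2: the background.} By \eqref{w} and Lemma \ref{expand}(ii), on $\{|r|\le\delta\}$ the function $\Theta$ is bounded in $C^{1,1/2}$ and equals $(\cosh r)^{-\gamma}+o(\delta)$ in $C^1$. Put
\[\bg=(g^0,g^1,g^2)=\big(\Theta(\zeta_l)-1,\ \partial_\phi\Theta(\zeta_l),\ \partial_r\Theta(\zeta_l)+\gamma r_l\big)_l .\]
Then $|g^d|_\infty=o(\delta)$. Since $\zeta_{l+1}-\zeta_l=h(i+O(\delta))$ and $|\nabla\Theta|\lesssim\delta$, the difference quotient $\nabla_hg^0_l=(g_{l+1}^0-g_l^0)/h$ satisfies
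\[|\nabla_hg^0-g^1|_\infty\lesssim\delta^2+h^{1/2}.\]
By \eqref{invb},
\begin{equation}\label{back}
\|\cL^{-1}\bg\|\lesssim o(\delta)+\Lambda\delta^2 .
\end{equation}
Parseval's identity also gives $\|g^0\|_0\lesssim\delta$. So the factor $1+a_l$ changes the background terms by $O(\delta^2)$, in $\|\cdot\|_0$ for $d=0$ and in $\|\cdot\|_{-1}$ for $d=1,2$.

\textbf{Step 3: the interaction terms.} For $l'\neq0$ with $|l'|\le\frac k2$ let
\[G_l^{d,l'}=(1+a_l)(1+a_{l-l'})\,\partial^dK(\zeta_l-\zeta_{l-l'}).\]
Modulo $2\pi i$, the argument of $K$ is $il'h$ plus a sequence of norm $\|\cdot\|_0\lesssim|l'|h\delta$, by \eqref{norms}. The function $K$ extends analytically to a polydisc of radius $\asymp|l'|h$ around $il'h$, where it is $O((|l'|h)^{-s})$. As $\|\cdot\|_0$ is submultiplicative, $G^{d,l'}$ differs from its first-order expansion in $(a,r,t)$ by a sequence of norm $\|\cdot\|_0$ at most
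\[C\delta^2(|l'|h)^{-s}\ \ (d=0),\qquad C\delta^2(|l'|h)^{-s-1}\ \ (d=1,2).\]
For $d=0$ we sum these bounds, using $\sum(|l'|h)^{-s}\lesssim\sigma$. For $d=1,2$ the function $\partial^dK$ is odd, so
\[\sum_{l'}G_l^{d,l'}=\frac12\sum_{l'}\big(G_l^{d,l'}-G_{l+l'}^{d,l'}\big).\]
By \eqref{norms} each difference gains a factor $|l'|h$ in the norm $\|\cdot\|_{-1}$, and we can sum again.

At $\bp=0$ the sum in \eqref{EK}, divided by $\sigma$, equals $1$ for $d=0$ and $0$ for $d=1,2$. The linear terms, together with $-\gamma r_l$ and the term in $\lambda$, are those of \eqref{defL}. We have thus obtained $\mathcal E=\cL\bp+\bg+\tilde\bg$, where
\[\|\tilde g^0\|_0+\|\tilde g^1\|_{-1}+\|\tilde g^2\|_{-1}\lesssim\delta^2+\Lambda h^{1/2}.\]
By \eqref{inva} and \eqref{back}, $\|\cL^{-1}\mathcal E-\bp\|\lesssim\Lambda\delta^2+o(\delta)\lesssim(\delta_0+o(1))\delta$.
\end{proof}

\subsection{The equation for the angle}\label{secangle}

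\begin{prop}\label{angle}
Let $1\le j<J$ and $\alpha=(j,0)$. Suppose that rings $j$ and $j+1$ are matched and that $E_0^0=E_0^1=E_0^2=0$ for ring $j$. Let $Y$ be the rotation field of the chart $x^\alpha$. Then
\[\Phi_\alpha(Y)=\ve\rho^n\big(c_*\mathfrak b'(\theta_j)+o(1)\big).\]
Here $c_*\ne0$ depends only on $n$, the ratio $\rho=\mu_0/h$ refers to ring $j$, and $\ve$ refers to ring $j+1$.
\end{prop}

\begin{proof}
We work in the chart $z=z_\alpha$ and put $v=\vs_\alpha u$. This function solves \eqref{eq} in $\{4\rho\le|z|\le\frac14\}$. By \eqref{M}, $U_\alpha=U+o(1)$. By assumption $\Phi_\alpha$ vanishes on the span $\mathfrak g_0$ of $X_0^0$ and $X_0^2$. In the chart $z$, this space is spanned by $z$ and $|z|^2e_1-2z_1z$.

\textbf{Step 1: the neck.} Let $\hat z=z/\rho$ and $\hat y=(x-x_0)/h=\hat z/|\hat z|^2$. The function $q_0|x-x_0|^{-s}$ reads $1$ in the chart $z$. So \eqref{far} and \eqref{H} give
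\[v=1+O(|z|^{3/2})-\frac{h^s}{q_0}|\hat z|^{-s}\big(H_0(x_0+h\hat y)+O(h^{3/2})\big).\]
We have $h^s/q_0\asymp\Lambda$, and $|H_0(x_0)|+h|\nabla H_0(x_0)|\lesssim\Lambda h^{3/2}$ by \eqref{EH} and symmetry. Up to $o(1)$, the function $-h^sq_0^{-1}H_0(x_0+h\hat y)$ is therefore the sum over $l\neq0$ of the first-order Taylor remainders at $\hat y=0$ of
\[(q_l/q_0)\,|\hat y-(x_l-x_0)/h|^{-s}.\]
These remainders are $O(|l|^{-n})$. Hence $|v|\lesssim1$, and
\[v(\rho\hat z)\to1+\chi_\infty(\hat z),\qquad\chi_\infty(\hat z)=|\hat z|^{-s}\sum_{l\in\mathbb Z\setminus\{0\}}\big(|\hat y-le_2|^{-s}-|l|^{-s}\big),\]
where the terms $\pm l$ are summed in pairs. The convergence holds in $C^1_{loc}(\{|\hat z|>4\})$ by elliptic estimates. The function $\chi_\infty$ is harmonic there, and at infinity
\begin{equation}\label{quad}
\chi_\infty=\frac{Q(\hat z)}{|\hat z|^{n+2}}+O(|\hat z|^{-n-1}),\qquad Q(\hat z)=s\Big(\sum_{l\ge1}l^{-n}\Big)\big(n\hat z_2^2-|\hat z|^2\big).
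\end{equation}

\textbf{Step 2: comparison with a regular solution.} Fix a small $r_0=r_0(n)$ and let $B=\{|z|<r_0\}$. By the implicit function theorem, \eqref{eq} has a $G$-invariant solution $\bar v$ in $B$, close to $U_\alpha$, with $\bar v=v$ on $\partial B$. The function $U_\alpha\varphi$, with $\varphi$ taken in the chart $x^\alpha$, solves the linearised equation in $B$. So Lemma \ref{expand}(i) and Schauder estimates give
\begin{equation}\label{vbar}
\bar v=U_\alpha(1+\ve\varphi)+o(\ve)\quad\text{in }C^4(\bar B).
\end{equation}
The difference $\chi=v-\bar v$ vanishes on $\partial B$, and satisfies $-\Delta\chi=c(z)\chi$ for $|z|\ge4\rho$ with $|c|\lesssim1$. If $r_0$ is small, $|z|^{-s}(1+|z|^{1/2})$ is a positive supersolution. Therefore $|\chi|\lesssim(\rho/|z|)^s$.

Let $\tilde\chi=\eta_1(\hat z)\chi$, where $\eta_1$ is a radial cut-off equal to $0$ for $|\hat z|\le5$ and to $1$ for $|\hat z|\ge6$. Then
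\[(-\Delta-f'(\bar v))\tilde\chi=g_1+g_2 .\]
Here $g_1$ collects the derivatives of the cut-off, so it is supported in $\{5\rho\le|z|\le6\rho\}$ and is $O(\rho^{-2})$. The term $g_2$ is supported in $\{|z|\ge5\rho\}$ and is $O(\chi^2)$.

The flux of $J_X(\bar v)$ through $\partial B$ is zero. On $\partial B$ we have
\[(J_X(v)-J_X(\bar v))\cdot\bn=(X\bar v)\,\partial_\bn\chi+\tfrac12(X\cdot\bn)(\partial_\bn\chi)^2 .\]
Since $X\bar v$ solves the linearised equation, \eqref{flux} and Green's formula give
\begin{equation}\label{green}
\Phi_\alpha(X)=-\int_B(X\bar v)(g_1+g_2)+\frac12\int_{\partial B}(X\cdot\bn)(\partial_\bn\chi)^2 .
\end{equation}

\textbf{Step 3: improved decay.} Take $X=z\in\mathfrak g_0$ in \eqref{green}. The left-hand side is zero and $X\bar v=\gamma\bar v(0)+O(|z|)$. As $2s\ge n-1$, we have $\int|g_2|\lesssim\rho^{n-1}$, and the boundary term is $O(\rho^{n-1})$. Hence $|\int g_1|\lesssim\rho^{n-1}$.

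Let $\mathcal G$ be the Dirichlet Green operator of $-\Delta$ in $B$, and let $\|g\|_*=\sup|z|^{n-1}|g|$. The bound on $\int g_1$ gives $\|\mathcal Gg_1\|_*\lesssim\rho^{n-1}$. Also $\|\mathcal Gg\|_*\lesssim r_0^2\|g\|_*$ for every $g$. Since $\tilde\chi=\mathcal G(g_1+c\tilde\chi)$ and $r_0$ is small, we obtain
\begin{equation}\label{decay}
|\chi|\lesssim(\rho/|z|)^{n-1},\qquad|\partial_\bn\chi|\lesssim\rho^{n-1}\ \text{ on }\partial B .
\end{equation}

\textbf{Step 4: conclusion.} Since $YU_\alpha=0$, \eqref{vbar} gives $Y\bar v=\ve U_\alpha\,Y\cdot\nabla\varphi+o(\ve)$. The map $X\mapsto(X\bar v(0),\partial_1(X\bar v)(0))$ is uniformly invertible from $\mathfrak g_0$ to $\R^2$. So there is $X_0\in\mathfrak g_0$, of size $O(\ve)$, such that $Z=(Y-X_0)\bar v$ vanishes at $0$ together with its gradient. The other first derivatives vanish by symmetry. Then $\|Z\|_{C^3(\bar B)}\lesssim\ve$, and
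\[Z=\ve U_\alpha(Y\cdot\nabla\varphi-\omega)+o(\ve)\quad\text{for some }\omega\in\cN .\]
Every $\omega\in\cN$ satisfies $\nabla^2\omega(e_2,e_2)+\omega=0$. The field $Y$ is Killing and its flow fixes $e_2$. Moreover $P_\alpha=\mathsf R_{\theta_j}(\infty)$ in the chart $x^\alpha$, and the round metric at $z=0$ is $(4+o(1))|dz|^2$. It follows that
\[\partial_2^2Z(0)=4\ve\,\mathfrak b'(\theta_j)+o(\ve).\]
The quadratic part $Z_2$ of $Z$ is harmonic, because $\Delta Z(0)=-f'(\bar v(0))Z(0)=0$.

Apply \eqref{green} to $X=Y-X_0$, for which $\Phi_\alpha(X)=\Phi_\alpha(Y)$. By \eqref{decay} and $2n-2\ge n+1$,
\[\int|Zg_2|\lesssim\ve\int_B|z|^2(\rho/|z|)^{n+1}\lesssim\ve\rho^{n+1}.\]
The boundary term is $O(\rho^{n+s})$, which is $o(\ve\rho^n)$ since $\rho^s\lesssim h^s=o(\ve)$. Finally, by Step 1, an integration by parts and \eqref{quad},
\[\rho^{-n}\int Zg_1=-\int_{\R^n}Z_2\,\Delta(\eta_1\chi_\infty)+o(\ve)=(n+2)\int_{\mathbb S^{n-1}}Z_2Q+o(\ve).\]
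As $Z_2$ is harmonic, the last integral is a positive dimensional constant times $\partial_2^2Z(0)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{precise}}\label{secproof}

\subsection{Trees of finite depth}

\begin{prop}\label{finite}
For every $J\ge1$ the parameters can be chosen so that all $c_\alpha$ vanish. The function $u$ then solves \eqref{eq} on the whole of $\Sn$.
\end{prop}

\begin{proof}
\textbf{Step 1: a degree argument.} The parameters range over a finite product of closed balls. We look for a zero of the continuous map with components
\[M_\alpha\quad(\alpha\text{ not the root}),\qquad\cL^{-1}\mathcal E\quad(\text{each ring}),\qquad\Phi_{(j,0)}(Y)\quad(1\le j<J).\]
In the last component $Y$ is the rotation field of the chart $x^{(j,0)}$. We multiply that component by the sign of $c_*\mathfrak b'(\theta_0)$.

We perform three successive linear homotopies. The first deforms the third components into the $\theta_j$. The second deforms the second components into the shapes $\bp$. The third deforms the $M_\alpha$ into the $(\nu_l-1,\xi_l)$.

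No zero occurs on the boundary. By \eqref{M}, the offsets at a zero are always interior. During the first two homotopies, all rings are matched at a zero, so the shapes are interior by Proposition \ref{ring}. During the first homotopy we also have $\mathcal E=0$ at a zero. Then Proposition \ref{angle} applies and excludes $\theta_j=\pm\theta_0$, because $\mathfrak b'$ is odd. The remaining variables are at the centres of their balls. So the degree is $\pm1$, and the map has a zero.

\textbf{Step 2: the multipliers vanish.} Consider such a zero. For every centre $\alpha$, the form $\Phi_\alpha$ vanishes on $\mathfrak g$. This is automatic for the root. For the other centres it holds because $\mathfrak g=\mathfrak g_0\oplus\R Y$.

For any vertex $\beta$ and any field $X$ that is bounded in the chart $x^\beta$, \eqref{core} gives
\begin{equation}\label{pair}
\int m_\beta\,Xu=\int\eta\,c_\beta\frac{XU}U\,U^{2^*}dx^\beta+o(|c_\beta|).
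\end{equation}
As $X$ runs over the dilation and the translations of $\mathbb C$, the functions $XU/U$ span the $O(n-2)$-invariant part of $\cN$, which contains $c_\beta$. So $|c_\beta|$ is controlled by the values of \eqref{pair} on these three fields. If $\beta$ is a centre, then $c_\beta$ is $G$-invariant, and the dilation and $e_1$ suffice.

Fix ring $j$, with centre $\alpha$. We have $E^0=E^1=0$ and $E_l^2=\lambda(1-\cos lh)$. A unit translation in the chart of a leaf $\beta=(j,l)$ has size $O(\mu)$ in the chart $x$. Hence $|c_\beta|\lesssim\mu|\lambda|/\sigma$. For $X\in\mathfrak g$ of unit size in the chart $x$, the field $X-X(x_l)$ is bounded in the chart $x^\beta$. Therefore
\[\Phi_{(j,l)}(X)=-\frac{c_n\varpi^2\lambda}\sigma\Big[(1-\cos lh)\frac{X(x_l)\cdot x_l}{|x_l|^2}+o(1)\Big].\]
This also holds if $(j,0)$ is a centre, since the left-hand side is then zero. Summing over $l$ and using $\Phi_\alpha(X)=0$, we get
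\[\int m_\alpha\,Xu=c_n\varpi^2\ve\lambda\Big[\frac1{2\pi}\int_0^{2\pi}(1-\cos\phi)\,X(e^{i\phi})\cdot e^{i\phi}\,d\phi+o(1)\Big].\]
The choices $X=x$ and $X=e_1$ give $|c_\alpha|\lesssim\ve|\lambda|$. For $X=Y$ the bracket is $-\frac12+o(1)$, while the left-hand side is $o(|c_\alpha|)$ by \eqref{pair}. So $\lambda=0$. It follows that $c_\alpha=0$, and that $c_\beta=0$ for every leaf of the ring.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $J\to\infty$ in Proposition \ref{finite}, along a subsequence for which the parameters of every ring converge. We obtain an infinite tree, which still satisfies Lemma \ref{geom}.

For a vertex $\beta$, let $g_\beta$ be the change of chart from $x^\beta$ to the chart of the root. Put $\ell_\beta=|g_\beta'(0)|$ and $o_\beta=g_\beta(0)$. By \eqref{nest}, the pole of $g_\beta$ lies in $\{|x^\beta|\ge2\}$. So $g_\beta$ multiplies distances by a factor $\asymp\ell_\beta$ on $\{|x^\beta|\le\frac32\}$. In the chart of the root,
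\begin{equation}\label{rootchart}
U_\beta(x)\asymp\ell_\beta^\gamma(\ell_\beta+|x-o_\beta|)^{-s}.
\end{equation}
Let $\ell_j=\ell_{(j-1,0)}$, and let $h_j,\sigma_j$ refer to ring $j$. Then $\ell_{(j,l)}\asymp\sigma_j^{-1/\gamma}\ell_j$. The nested balls $B_{(j,0)}$ thus shrink to a point $x_\infty\in\mathbb C$.

By Lemma \ref{geom}(iii) the solutions are locally bounded on $\Sn\setminus\{x_\infty\}$. A subsequence converges there in $C^2_{loc}$ to a solution $u$ of \eqref{eq}, which satisfies
\begin{equation}\label{limit}
|u|\le\tfrac32W,\qquad|u-\vs_\beta U_\beta|\le\big(o(1)+\tfrac32\tau_\beta\big)U_\beta\quad\text{for every }\beta .
\end{equation}
Put $1/R_j=h_j^{3/2}\ell_j$, so that $R_j/R_{j-1}\asymp\sigma_j^{1/\gamma}$. For $j\ge2$ let
\[\Omega_j'=\{1/R_j\le|x-x_\infty|\le1/R_{j-1}\}.\]
We have $\mu=o(h^{3/2})$ and $h^{3/2}=o(h)$. So $\Omega_j'$ is contained in $B_{(j-1,0)}$, and it does not meet the balls of ring $j+1$. It contains the set $\{|x^\beta|\le\frac12\}$ for every leaf $\beta$ of ring $j$.

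On $\Omega_j'$, Lemma \ref{geom}(iii) gives $|u|\lesssim\max U_\beta$, where $\beta$ runs over ring $j$ and the two vertices $(j-1,0)$ and $(j-2,0)$. For these vertices \eqref{rootchart} gives
\[|x-x_\infty|^\gamma U_\beta\lesssim\big(1+|o_\beta-x_\infty|/\ell_\beta\big)^\gamma\lesssim\sigma_j .\]
Hence $\int_{\Omega_j'}|u|^{2^*}\lesssim k_j$ and $\sup_{\Omega_j'}|x-x_\infty|^\gamma|u|\lesssim\sigma_j$.

Conversely, by \eqref{limit} each of the $k_j-1$ leaves contributes $\gtrsim1$ to the energy. For $\beta=(j,k_j/2)$ we have $d:=|o_\beta-x_\infty|\asymp\ell_j$, and therefore $(-1)^jd^\gamma u(o_\beta)\gtrsim\sigma_j$. Now consider the point $x_\infty+de_n$, which lies on the same sphere. In the chart of $\alpha=(j-1,0)$ it is at distance $\gtrsim1$ from $\cC$, and it satisfies $|y_\alpha|\lesssim1$. So $\tau_\alpha=o(1)$ at this point, and $(-1)^{j-1}d^\gamma u\gtrsim1$ there.

The Kelvin transform $|x|^{-s}u(x_\infty+x/|x|^2)$ is an entire solution of \eqref{eq}. This transformation maps $\Omega_j'$ to $\Omega_j$, and it preserves the energy and the quantity $|x-x_\infty|^\gamma u$. The theorem follows.
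\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every bounded sequence $(k_j)$ in Theorem \ref{precise} gives a solution with the stated decay and energy growth. It remains to count them. A conformal map relating two of these solutions fixes their singular point $\infty$, so it is a similarity.

Let $k'=k_*$ and $k''=2^Nk_*$, with $k_*$ even. Choose integers $T_i$ with $T_{i+1}/T_i\to\infty$ and $T_{i+1}-T_i>N$. On each block $T_i\le j<T_{i+1}$ let $k_j$ be constant, equal to $k'$ or to $k''$, apart from at most $N$ transitional terms at the start of the block. Let $k$ be the value chosen on the $i$-th block. If $i$ is large and $\log R\asymp\sqrt{T_iT_{i+1}}$, Theorem \ref{precise} gives
\[\frac1{\log R}\int_{B(0,R)}|u|^{2^*}\asymp\frac k{\log k},\]
with constants that depend only on $n$. Fix $N$ so large that this distinguishes $k'$ from $k''$. A similarity changes large radii by a bounded factor. So two choices that differ on infinitely many blocks give inequivalent solutions, and there are uncountably many such choices.
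\end{proof}

\appendix

\section{Technical results}

\subsection{The linearised equations of a ring}

Let $\kappa(\phi)=|2\sin(\phi/2)|^{-s}$, and write $\langle g\rangle=\sigma^{-1}\sum_{l=1}^{k-1}g(lh)$. Put
\[A_m=\langle\kappa\cos m\phi\rangle,\quad B_m=-\langle\kappa'\sin m\phi\rangle,\quad C_m=\langle\kappa''(1-\cos m\phi)\rangle,\quad D_m=\Big\langle\kappa\,\frac{\sin^2(m\phi/2)}{\sin^2(\phi/2)}\Big\rangle .\]
At $r=0$ we have $K=\kappa$, $\partial_rK=0$ and $\partial_r^2K=-s\kappa/(4\sin^2\frac\phi2)$. So the linear part of $\mathcal E$ in \eqref{EK} is the map $\cL\bp=(g^0,g^1,g^2)$ given by
\begin{equation}\label{defL}
\begin{aligned}
\hat g_m^0&=-A_m\hat a_m+iB_m\hat t_m,\qquad\hat g_m^1=-iB_m\hat a_m-C_m\hat t_m,\\
\hat g_m^2&=\gamma(D_m-1)\hat r_m-\lambda\,(1-\cos lh)^{\wedge}_m .
\end{aligned}
\end{equation}

\begin{lemma}\label{circ}
For $k$ even and large, $\cL$ is an isomorphism from the vector space of shapes onto the triples $\bg$ of even, odd and even real sequences. Moreover
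\begin{align}
\|\cL^{-1}\bg\|&\lesssim\Lambda\big(\|g^0\|_0+\|g^1\|_{-1}+\|g^2\|_{-1}\big),\label{inva}\\
\|\cL^{-1}\bg\|&\lesssim|g^0|_\infty+|\nabla_hg^0|_\infty+\Lambda|g^1-\nabla_hg^0|_\infty+|g^2|_\infty .\label{invb}
\end{align}
\end{lemma}

The second estimate matters only when $n=3$, where it avoids the loss of a factor $\log k$.

\begin{proof}
\textbf{Step 1: $A_m$ is non-increasing for $0\le m\le k/2$.} For $0\le j<k/2$ let $d_j=A_j-A_{j+1}$ and $\vartheta=(2j+1)\pi/k$. Then
\[\sigma d_j=\sum_{l=1}^{k-1}b_l\sin l\vartheta,\qquad b_l=\big(2\sin(lh/2)\big)^{1-s}.\]
The sequence $b_l$ is positive, convex and symmetric about $k/2$. So it is a nonnegative combination of $1$ and of the sequences $(N-l)_++(N-k+l)_+$ with $2\le N\le k/2$. We have $\sin(k-l)\vartheta=\sin l\vartheta$, and
\[\sum_{l=1}^{k-1}\sin l\vartheta=\cot\frac\vartheta2>0,\qquad\sum_{l\ge1}(N-l)_+\sin l\vartheta=\frac{N\sin\vartheta-\sin N\vartheta}{4\sin^2(\vartheta/2)}\ge0 .\]
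Thus $d_j\ge0$. If $s=1$, then $d_j=\sigma^{-1}\cot(\vartheta/2)$.

\textbf{Step 2: exact formulas.} Fix $1\le m\le k/2$ and drop this index. Let
\[\beta=\sum_{j<m}(j+\tfrac12)d_j,\qquad\beta'=\sum_{j<m}(j+\tfrac12)^2d_j .\]
We use the identities
\begin{gather*}
\kappa'=-\frac s2\kappa\cot\frac\phi2,\qquad\kappa''=\Big(\frac{s(s+1)}{4\sin^2(\phi/2)}-\frac{s^2}4\Big)\kappa,\\
\cot\frac\phi2\,\sin m\phi=1+2\sum_{0<j<m}\cos j\phi+\cos m\phi,\qquad\frac{\sin^2(m\phi/2)}{\sin^2(\phi/2)}=\sum_{|j|<m}(m-|j|)\cos j\phi .
\end{gather*}
Summation by parts then gives $D\ge m^2A$ and
\begin{equation}\label{BC}
B=s(mA+\beta),\qquad C=\frac{s(s+1)}2\big(m^2A+2m\beta-\beta'\big)-\frac{s(s-1)}8(1-A).
\end{equation}
In particular, if $A\ge0$,
\begin{equation}\label{det}
B^2-AC\ge\frac{s(s-1)}2(mA+\beta)^2+\frac{s(s+1)}2\big(\beta^2+A\beta'\big).
\end{equation}
The sums defining $C$ and $D$ have nonnegative terms. Keeping only $l=1$, we get $C\gtrsim m^2/\Lambda$ and $D\gtrsim m^2/\Lambda$.

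\textbf{Step 3: bounds on the symbols.} Suppose first that $s=1$. Then $(j+\frac12)d_j\lesssim1/\Lambda$ for all $j$, and the reverse inequality holds for $j<k/4$. So $\beta\asymp m/\Lambda$, $\beta'\asymp m^2/\Lambda$ and $1-A\lesssim\Lambda^{-1}\log(m+1)$.

Suppose next that $s\ge2$. Then $\Lambda\asymp1$, $\beta\le2m$ and $\beta'\le2m^2$. Also
\[1-A_j\lesssim\sum_{l\ge1}l^{-2}\min\big(1,(jlh)^2\big)\lesssim jh .\]
If $A\le\frac12$, the $d_j$ with $ck\le j<m$ therefore have sum at least $\frac14$, for some $c=c(n)>0$. In that case $\beta\gtrsim k\ge m$.

In all dimensions we deduce that
\begin{equation}\label{lower}
B^2-AC\gtrsim\frac{m^2}\Lambda\Big(|A|+\frac1\Lambda\Big).
\end{equation}
For $A\ge0$ this follows from \eqref{det}. For $A<0$ we write $B^2-AC=B^2+|A|C$. Here $\beta\gtrsim m/\Lambda$, so either $|A|\gtrsim1/\Lambda$ or $B\ge\beta/2$, and \eqref{lower} follows. By \eqref{BC} we also have
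\begin{equation}\label{upper}
\frac{|B|}m+\frac{|C|}{m^2}\lesssim|A|+\frac1\Lambda,\qquad\frac{|B-mA|}m+\frac{|C-mB|}{m^2}\lesssim\frac1\Lambda .
\end{equation}
Finally, if $A<\frac12$, then $\Lambda\lesssim\log(m+1)$ and $m\to\infty$ with $k$. If $A\ge\frac12$ and $m\ge2$, then $D-1\ge m^2/4$. With $\Lambda_m=\min(\Lambda,\log(m+1))$ we conclude that
\begin{equation}\label{Lm}
|A|+\frac1\Lambda\gtrsim\frac1{\Lambda_m},\qquad\text{and}\qquad D-1\gtrsim\frac{m^2}{\Lambda_m}\ \text{ for }m\ge2 .
\end{equation}

\textbf{Step 4: inversion.} For $m\ne0$ the first line of \eqref{defL} is solved by
\[\hat a_m=\frac{C\hat g_m^0+iB\hat g_m^1}{B^2-AC},\qquad\hat t_m=\frac{A\hat g_m^1-iB\hat g_m^0}{B^2-AC}.\]
Write $\hat g_m^1=im\hat g_m^0+\hat g_m'$. Then \eqref{lower}, \eqref{upper} and \eqref{Lm} give
\[|\hat a_m|+|m||\hat t_m|\lesssim\Lambda_{|m|}|\hat g_m^0|+\Lambda|\hat g_m'|/|m| .\]
For $m=0$ we have $\hat a_0=-\hat g_0^0$ and $\hat t_0=\hat g_0^1=0$. In the second line of \eqref{defL}, $D_{\pm1}=1$ and $D_0=0$. So the modes $\pm1$ determine $\lambda$, and the mode $0$ then determines $\hat r_0$. For $|m|\ge2$ we have $|m||\hat r_m|\lesssim\Lambda_{|m|}|\hat g_m^2|/|m|$. This proves that $\cL$ is invertible, and gives \eqref{inva}.

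For \eqref{invb} we use $\Lambda_m\le\log(m+1)$, the Cauchy--Schwarz inequality and Parseval's identity. The latter gives $\sum m^2|\hat g_m^0|^2\lesssim|\nabla_hg^0|_\infty^2$. The symbol of $\nabla_h$ is $im+O(m^2h)$, so
\[\sum_{m\ne0}\frac{|\hat g_m'|}{|m|}\lesssim|g^1-\nabla_hg^0|_\infty+h\sqrt k\,|\nabla_hg^0|_\infty .\]
Since $\Lambda h\sqrt k\lesssim1$, \eqref{invb} follows.
\end{proof}

\subsection{Nondegeneracy of the torque}

\begin{lemma}\label{ode}
The function $\mathfrak b$ is even, and $\mathfrak b''(0)=-\frac{n(n-2)}8\varphi(\infty)\ne0$.
\end{lemma}

\begin{proof}
Write the points of $\Sn\subset\R^2\times\R^{n-1}$ as $(\omega_1\sin\vartheta,\omega_2\cos\vartheta)$, with $\omega_1,\omega_2$ unit vectors. Then $\cC=\{\vartheta=\frac\pi2\}$, and $\vartheta=|\theta|$ at the point $\mathsf R_\theta(\infty)$. The function $\varphi$ depends only on $\vartheta$. It is smooth at $\vartheta=0$ and solves
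\[\varphi''+\big(\cot\vartheta-(n-2)\tan\vartheta\big)\varphi'+n\varphi=0\quad\text{on }(0,\tfrac\pi2).\]
If $\varphi$ vanished at $\vartheta=0$, it would vanish almost everywhere. This is impossible since $L\varphi\neq0$. The power series of the regular solution is
\[\varphi=\varphi(\infty)\Big(1-\frac n4\vartheta^2+\Big(\frac{5n}{96}-\frac{n^2}{64}\Big)\vartheta^4+O(\vartheta^6)\Big).\]
At $\mathsf R_\theta(\infty)$ the vector $e_2$ is tangent to the circle described by $\omega_1$. Therefore
\[\mathfrak b(\theta)=(\varphi+\varphi'\cot\vartheta)\big|_{\vartheta=|\theta|}=\varphi(\infty)\Big(1-\frac n2-\frac{n(n-2)}{16}\theta^2+O(\theta^4)\Big).\qedhere\]
\end{proof}

\end{document}
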